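# Spectral multiplicity and rigidity of Lebesgue spectrum for $\mathbb Z^d$ substitutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bartlett, extending Queffélec, described the maximal spectral type of an aperiodic block substitution. We determine the full unitary equivalence class, multiplicities included, for substitutions of constant shape, and show that it is computable. We also prove a rigidity theorem: every Lebesgue component comes from a projection-valued trigonometric polynomial on whose range the normalised Fourier matrix acts isometrically. It follows that all bijective substitutions, commutative or not, have singular spectrum, which settles a problem left open by Bartlett. We also strengthen the Berlinkov–Solomyak eigenvalue condition and extend it to $\mathbb Z^d$, and we show that the Lyapunov exponent test for singularity is necessary as well as sufficient.

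## 1. Introduction

### 1.1 Setting

Let $L$ be an integer $d\times d$ matrix all of whose eigenvalues have modulus greater than $1$, and put $Q=|\det L|$. Let $D\ni0$ be a complete set of residues of $\mathbb Z^d/L\mathbb Z^d$, and put $D_m=D+LD+\dots+L^{m-1}D$. We make the usual Følner assumption:
$$|D_m\setminus(D_m+k)|=o(Q^m)\qquad\text{for each }k\in\mathbb Z^d .$$
*Block substitutions* (Bartlett's $\mathbf q$-substitutions) are the case $L=\operatorname{diag}(q_1,\dots,q_d)$, $D=\prod_i\{0,\dots,q_i-1\}$, with all $q_i\ge2$.

A substitution $\zeta$ on a finite alphabet $\mathcal A$ is given by *instructions* $r_j:\mathcal A\to\mathcal A$, $j\in D$, through $(\zeta x)_{Lk+j}=r_j(x_k)$. It is *bijective* if every $r_j$ is a bijection. Put $(R_j)_{ab}=1$ if $r_j(b)=a$ and $0$ otherwise. The *Fourier matrix* is $R(z)=\sum_jR_jz^j$, and the *substitution matrix* is $M=\sum_jR_j$.

Let $X$ be the subshift of configurations whose finite patterns occur in the patterns $\zeta^m(a)$, with shift $(T^kx)_l=x_{l+k}$. Throughout, $\zeta$ is primitive and aperiodic. We use two standard facts [Mi, Mo, So1, So2, Ca]:

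* $X$ has a unique invariant probability measure $\mu$, and every letter has positive frequency.
* Every $x\in X$ is uniquely of the form $T^j\zeta y$ with $j\in D$ and $y\in X$.

Bartlett also allows non-primitive block substitutions. Their ergodic measures are those of the primitive components of a power of $\zeta$ [CS; Ba, §1.1], so our results apply to them component by component.

Put $U^kf=f\circ T^{-k}$ on $H=L^2(X,\mu)$. Spectral measures on $\mathbb T^d\subset\mathbb C^d$ are defined by $\int z^k\,d\sigma_{f,g}=\langle U^kf,g\rangle$. Haar measure is written $dz$. Define $\tau:\mathbb T^d\to\mathbb T^d$ by $(\tau z)^k=z^{Lk}$. Let $\nu_m$ be the uniform probability measure on $\ker\tau^m$, and put $\omega=\sum_{m\ge1}2^{-m}\nu_m$. For a matrix function $B$ write
$$B^{(m)}(z)=B(z)B(\tau z)\cdots B(\tau^{m-1}z).$$

### 1.2 Previous results

**Spectral type.** The main theorem of Bartlett [Ba, §3.4], due to Queffélec [Qu] for $d=1$ and height one, concerns block substitutions. It states that the maximal spectral type is $\omega*\sum\lambda_i$, for finitely many $\tau$-ergodic measures $\lambda_i$ with computable Fourier coefficients. It gives no multiplicities. For $d=1$, Queffélec [Qu, Ch. 11] relates the multiplicity to the rank of the matrix of correlation measures. Frank and Mañibo [FM] obtain multiplicity bounds for spin substitutions.

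**Bijective substitutions.** Singularity is known when the instructions commute [Qu, BG, Ba, BGM]. Bartlett verified it for some non-commutative examples and, by computer, for $d=1$ with length and alphabet size at most $5$. He suggested that it always holds [Ba, §4.1].

**Eigenvalues.** For $d=1$, Berlinkov and Solomyak [BeS] proved that a Lebesgue component forces $M$ to have an eigenvalue of modulus $\sqrt Q$. They expected this to extend to higher dimensions.

**Lyapunov exponents.** The inequality $\chi<\frac12\log Q$, where
$$\chi=\lim_m\frac1m\int\log\|R^{(m)}(z)\|\,dz,$$
is a known sufficient test for singularity [Ma, BGM, BuS]. Mañibo [Ma] left open whether non-abelian bijective substitutions satisfy it.

**Examples with Lebesgue spectrum.** The standard constructions [Qu, Fr, CGS, FM] generalise the Rudin–Shapiro substitution. In them a block of $Q^{-1/2}R(z)$ is unitary for all $z$.

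### 1.3 New results

Let $K\subset H$ be the space of functions of the coordinate $x_0$, identified with $\mathbb C^{\mathcal A}$. Call a subspace $E\subset K$ *invariant* if $f\circ r_j\in E$ for all $f\in E$ and $j\in D$. Call it *minimal* if it is a minimal nonzero invariant subspace. Given a basis $f_1,\dots,f_s$ of an invariant subspace, define
$$Q^{-1/2}f_a\circ r_j=\sum_b(B_j)_{ab}f_b,\qquad B(z)=\sum_{j\in D}B_jz^j,\qquad \Sigma=(\sigma_{f_a,f_b})_{a,b}.$$
For minimal $E$ we always choose the basis so that
$$\sum_jB_j^*B_j=I\quad\text{and}\quad\lambda:=\operatorname{tr}\Sigma\ \text{ is a probability measure}.\tag{1}$$
Lemma 2 shows that this is possible.

Borrowing a term from [MK], call a subspace $V\subset\mathbb C^s$ *dark at $z$* if $B^{(m)}(w)|_V$ is a scalar multiple of an isometry (possibly zero) for all $m\ge1$ and all $w\in\tau^{-m}z$. Let $n(E)$ be the largest dimension of a subspace that is dark at some point of $\mathbb T^d$.

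**Theorem A (spectral classification).** Let $E_1,\dots,E_t$ be a maximal family of pairwise orthogonal minimal subspaces of $K$. Let $\lambda_i$ be their measures and put $n_i=n(E_i)$.

1. The representation $U$ is unitarily equivalent to multiplication by the characters $z^k$ on
$$\bigoplus_{i=1}^tL^2(\mathbb T^d,\ \omega*\lambda_i;\ \mathbb C^{n_i}).$$
2. Each $\lambda_i$ is $\tau$-invariant and ergodic. Hence $\omega*\lambda_i$ is discrete, singular continuous, or Haar measure. If $\lambda_i\ne\lambda_{i'}$, then $\omega*\lambda_i\perp\omega*\lambda_{i'}$.
3. A terminating algorithm computes the $n_i$, finds the type of each $\lambda_i$, and decides which $\lambda_i$ coincide. Spectral isomorphism of two substitutions with the same $(L,D)$ is decidable.

Forgetting the $n_i$ in parts 1 and 2 gives Bartlett's decomposition, which our proof does not use. Let $N=\sum_{i:\lambda_i=dz}n_i$ be the multiplicity of the Lebesgue component.

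**Theorem B (rigidity).** For a minimal subspace $E$, with $n=n(E)$, the following are equivalent.

1. The measure $\lambda$ is not singular.
2. The equation $Y(z)=B(z)Y(\tau z)B(z)^*$ on $\mathbb T^d$ has a nonzero matrix Laurent polynomial solution.
3. $\Sigma=n^{-1}P(z)\,dz$, where $P$ is a Laurent polynomial solution of that equation and every $P(z)$ is an orthogonal projection of rank $n$.

When these hold, $n\ge2$.

The Rudin–Shapiro mechanism is the case $P=I$. Theorem B says that, once $P$ is allowed to be a polynomial, there is no other source of Lebesgue spectrum.

**Theorem C.**

1. Every bijective substitution has purely singular spectrum. It suffices that $r_j$ be bijective for each vertex $j$ of the convex hull of $D$. For a block substitution, two opposite corners suffice.
2. The characteristic polynomial of $M$ has a monic factor in $\mathbb Z[x]$ of degree $N$, all of whose roots have modulus $\sqrt Q$. In particular $N$ is even unless $Q$ is a square. In all cases $N\ne1$.
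3. If $N>0$, there is $c>0$ with $\|R^{(m)}(z)\|\ge cQ^{m/2}$ for all $m$ and $z$. If $N=0$, there are $C,\eta>0$ with $\int\|R^{(m)}\|\,dz\le CQ^{(1/2-\eta)m}$ for all $m$. Hence the spectrum is singular if and only if $\chi<\frac12\log Q$.

Part 1 settles Bartlett's problem. Parts 1 and 3 together answer Mañibo's question.

## 2. Decomposition

Lemma 1 adapts the theory of finitely correlated representations of Cuntz algebras [BJKW, DKS]. Lemma 2 uses the Perron–Frobenius argument for positive maps [EH].

The measure $F\mapsto Q\mu(\zeta F)$ is an invariant probability measure, so it equals $\mu$. We may therefore define an isometry $S$ of $H$ by $Sf=\sqrt Q\,f\circ\zeta^{-1}$ on $\zeta X$ and $Sf=0$ elsewhere. It satisfies $SU^k=U^{Lk}S$.

For each $m$, the isometries $S_{m,j}=U^jS^m$, $j\in D_m$, have orthogonal ranges $L^2(T^j\zeta^mX)$ with sum $H$. They are the products of length $m$ of the operators $S_j=U^jS$, $j\in D$. For $f\in K$ we have $S_j^*f=Q^{-1/2}f\circ r_j$.

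If $E\subset K$ is invariant, the spaces $E^{[m]}=\bigoplus_{j\in D_m}S_{m,j}E$ increase with $m$. Let $H(E)$ be the closure of their union. It is invariant under all $S_j$ and $S_j^*$. It is also invariant under $U$, because by the Følner condition $U^k$ is the strong limit of
$$\sum_{j,\,j+k\in D_m}S_{m,j+k}S_{m,j}^* .$$

**Lemma 1.** We have $H=\bigoplus_iH(E_i)$. Moreover, $K_0=\bigoplus_iE_i$ contains every minimal subspace, and it is defined over $\mathbb Q$.

*Proof.* Suppose $f$ depends only on the coordinates in a finite set $F$. If $j+F\subset D_m$, then $S_{m,j}^*f\in K$. The sets $T^j\zeta^mX$ for the remaining $j\in D_m$ have total measure $o(1)$. Hence $H(K)=H$.

We claim that if $H(E)=H$, then $E$ meets every nonzero finite-dimensional subspace $K'\subset H$ that is invariant under all $S_j^*$. Otherwise $\operatorname{dist}(g,E)\ge\varepsilon\|g\|$ on $K'$ for some $\varepsilon>0$. Then for $g\in K'$ and all $m$,
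$$\operatorname{dist}(g,E^{[m]})^2=\sum_{j\in D_m}\operatorname{dist}(S_{m,j}^*g,E)^2\ge\varepsilon^2\|g\|^2,$$
which contradicts $H(E)=H$.

The spaces $H(E_i)$ are pairwise orthogonal, since the $E_i^{[m]}$ are. Their joint orthogonal complement $H'$ reduces the $S_j$. Suppose $H'\neq0$. Since $H(K)=H$, the projection $K'$ of $K$ onto $H'$ is nonzero, and it is invariant under the $S_j^*$. By the claim, $K'\cap K\ne0$. This intersection contains a minimal subspace orthogonal to all the $E_i$, contradicting maximality.

Thus $H(K_0)=H$. By the claim, $K_0$ meets, and so contains, every minimal subspace. So $K_0$ is the socle of $K$ as a module over the algebra generated by the maps $f\mapsto f\circ r_j$. The socle is the subspace annihilated by the radical of that algebra, and the radical is defined over $\mathbb Q$. ∎

### The renormalisation equation

For a scalar or matrix measure $\Xi$, define its pull-back by
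$$\int\varphi\,d\tau^*\Xi=\int Q^{-1}\sum_{\tau w=z}\varphi(w)\,d\Xi(z).$$
Let $E$ be any invariant subspace, and let $f=(f_a)$ be a basis, written as a column. Then $f=\sum_jB_jU^jSf$. The spectral matrix measure of $Sf$ is $\tau^*\Sigma$, as one sees by comparing Fourier coefficients. Therefore
$$\Sigma=\mathcal T\Sigma,\qquad\text{where }\ \mathcal T\Xi:=B\,(\tau^*\Xi)\,B^*.\tag{2}$$
The map $\mathcal T$ is positive and weak\* continuous.

Write $B^{(m)}(z)=\sum_{j\in D_m}B^{(m)}_jz^j$. The matrix $Q^{m/2}B^{(m)}_j$ represents composition with one of the finitely many maps $\mathcal A\to\mathcal A$. Hence
$$\|B_j^{(m)}\|\le CQ^{-m/2}.\tag{3}$$

The coefficients $c(k)=\int z^{-k}d\Xi$ of any fixed point $\Xi$ of $\mathcal T$ satisfy
$$c(k)=\sum_{\substack{i,i'\in D_m,\ l\in\mathbb Z^d\\ i-i'+L^ml=k}}B_i^{(m)}c(l)B_{i'}^{(m)*}.\tag{4}$$
Each $i$ occurs in exactly one term, and that term has $l=0$ exactly when $i-k\in D_m$. By (3) and the Følner condition, every bounded solution of (4) satisfies
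$$c(k)=\lim_m\sum_{i,\,i-k\in D_m}B_i^{(m)}c(0)B_{i-k}^{(m)*}.\tag{5}$$
Let $\Gamma=\Sigma(\mathbb T^d)>0$ be the Gram matrix of the basis. Then (5) gives
$$\mathcal T^m(\Gamma\,dz)\to\Sigma\quad\text{weak*}.\tag{6}$$

**Lemma 2.** Let $E$ be minimal. Every finite matrix measure fixed by $\mathcal T$ is a scalar multiple of $\Sigma$. The basis can be chosen to satisfy (1), and then $\lambda$ is $\tau$-invariant and ergodic.

*Proof.* By minimality, the $B_j$ have no common invariant subspace other than $0$ and $\mathbb C^s$. Put $\Psi(Y)=\sum_jB_jYB_j^*$. By (4), the total mass of a fixed point of $\mathcal T$ is fixed by $\Psi$.

Let $Y$ be a Hermitian fixed point of $\Psi$. Choose $\alpha\in\mathbb R$ so that $Y-\alpha\Gamma$ is positive semidefinite and singular. Its range is invariant under the $B_j$, so $Y=\alpha\Gamma$. Since $\Psi$ commutes with taking adjoints, its fixed space is $\mathbb C\Gamma$. The first assertion now follows from (5).

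We have $\operatorname{tr}(\Gamma\,\Psi^{*m}(I))=\operatorname{tr}\Gamma$ for all $m$. So the Cesàro averages of $\Psi^{*m}(I)$ have a nonzero limit point $G\ge0$, and $G=\sum_jB_j^*GB_j$. The kernel of $G$ is invariant under the $B_j$, so $G>0$. Replacing $f$ by a suitable multiple of $G^{1/2}f$ gives (1).

Distinct digits are incongruent modulo $L\mathbb Z^d$, so (1) gives
$$Q^{-1}\sum_{\tau w=z}B(w)^*B(w)=I\qquad\text{for all }z.\tag{7}$$
Thus $\tau$ pushes $\operatorname{tr}\mathcal T\Xi$ forward to $\operatorname{tr}\Xi$, for every $\Xi$. In particular $\lambda$ is invariant. If $F=\tau^{-1}F$, then $1_F\Sigma$ is fixed by $\mathcal T$. It is therefore a multiple of $\Sigma$, and $\lambda(F)\in\{0,1\}$. ∎

## 3. Proof of Theorem A

The use of the arithmetic–geometric mean inequality below is modelled on [MK].

**Lemma 3.** Let $E$ be minimal and $n=n(E)$. Then $\Sigma=n^{-1}P\lambda$, where $P$ is a measurable field of orthogonal projections of rank $n$.

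*Proof.* Let $W=d\Sigma/d\lambda$, chosen so that $W\ge0$ and $\operatorname{tr}W=1$ everywhere. Put $p(w)=\operatorname{tr}\big(B(w)W(\tau w)B(w)^*\big)$. By (2),
$$\lambda=p\cdot\tau^*\lambda,\qquad B(w)W(\tau w)B(w)^*=p(w)W(w)\quad\text{for }\tau^*\lambda\text{-a.e. }w.\tag{8}$$
Since $p>0$ holds $\lambda$-a.e., we have $\operatorname{rank}W\le\operatorname{rank}W\circ\tau$ $\lambda$-a.e. By invariance and ergodicity, the rank is a.e. equal to a constant $n'$.

Let $\delta(z)$ be the geometric mean of the $n'$ largest eigenvalues of $W(z)$, and let $P(z)$ be the projection onto its range. Let $G(w)$ be the compression of $B(w)^*B(w)$ to the range of $W(\tau w)$. By (8),
$$p(w)\delta(w)=(\det G(w))^{1/n'}\delta(\tau w).$$
Integrate against $\tau^*\lambda$. The arithmetic–geometric mean inequality and (7) give
$$\int\delta\,d\lambda=\int\frac{\delta(z)}Q\sum_{\tau w=z}(\det G(w))^{1/n'}d\lambda(z)\le\int\frac{\delta(z)}Q\sum_{\tau w=z}\frac{\operatorname{tr}G(w)}{n'}\,d\lambda(z)=\int\delta\,d\lambda .$$
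So equality holds. As $\delta>0$ a.e., $G(w)$ is scalar for $\tau^*\lambda$-a.e. $w$, and the scalar is $p(w)$. Hence $B(w)P(\tau w)B(w)^*=p(w)P(w)$, which says that $P\lambda$ is fixed by $\mathcal T$. By Lemma 2, $W=P/n'$. After a change on a null set, we may assume that $P$ has rank $n'$ everywhere.

It remains to show that $n'=n$. The equation $\Sigma=\mathcal T^m\Sigma$ shows that for $\lambda$-a.e. $z$ and every $w\in\tau^{-m}z$, the matrix $B^{(m)}(w)P(z)B^{(m)}(w)^*$ is a multiple of $P(w)$. So the range of $P(z)$ is dark at $z$ for a.e. $z$, and $n'\le n$.

Conversely, let $V$ be dark at $z_0$, of dimension $n$, with orthogonal projection $P_V$. Let $\Xi_0$ be the point mass $n^{-1}P_V$ at $z_0$, and put $\Xi_m=\mathcal T^m\Xi_0$. By (7), $\operatorname{tr}\Xi_m$ is a probability measure. By darkness,
$$0\le\Xi_m\le n^{-1}(\operatorname{tr}\Xi_m)I .$$
A weak\* limit point of the Cesàro averages of the $\Xi_m$ is fixed by $\mathcal T$, so it equals $\Sigma$. Hence $P/n'\le I/n$, that is, $n\le n'$. ∎

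### Parts 1 and 2

Let $E$ be minimal, and let $Z_m$ be the closed $U$-invariant subspace generated by $S^mE$. These spaces increase, and $E^{[m]}\subset Z_m\subset H(E)$. The spectral matrix measure of $S^mf$ is
$$(\tau^m)^*\Sigma=n^{-1}(P\circ\tau^m)\cdot(\tau^m)^*\lambda .$$
Since $\lambda$ is invariant, comparison of Fourier coefficients gives $(\tau^m)^*\lambda=\nu_m*\lambda$. So $Z_m$ has spectral type $\nu_m*\lambda$ and constant multiplicity $n$.

Multiplicities add under direct sums. Therefore $Z_{m+1}\ominus Z_m$ has multiplicity $n$ on the part of $\nu_{m+1}*\lambda$ singular to $\nu_m*\lambda$, and multiplicity $0$ elsewhere. Thus $H(E)\cong L^2(\omega*\lambda;\mathbb C^n)$, and Lemma 1 gives part 1.

Ergodicity was proved in Lemma 2. Haar measure is $\tau$-ergodic, so $\lambda$ is either Haar measure or singular. An ergodic measure with an atom is carried by a periodic orbit. Convolution with $\omega$ preserves each of the three types. Finally, the set of generic points of $\lambda$ equals its own preimage under $\tau$, so it carries $\omega*\lambda$. These sets are disjoint for distinct ergodic measures. This proves part 2.

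### A finite linear representation

Choose a Euclidean norm on $\mathbb R^d$ with $\theta=\|L^{-1}\|<1$, and let $\Delta=\max_{j\in D}|j|$. Take $\rho$ so large that $\theta(\rho+3\Delta)<\rho$, and put $\Omega=\{k\in\mathbb Z^d:|k|\le\rho\}$.

Let $c(k)$ be the Fourier coefficients of $\Sigma$, and put $\mathbf x(k)=(c(k+u))_{u\in\Omega}$. For $j\in D$ and $u\in\Omega$, equation (4) with $m=1$ expresses $c(Lk+j+u)$ through the values $c(k+u')$ with $u'=L^{-1}(j+u-i+i')\in\Omega$. So there are explicit matrices $A_j$ such that
$$\mathbf x(Lk+j)=A_j\mathbf x(k)\qquad(k\in\mathbb Z^d,\ j\in D).\tag{9}$$

### Part 3

We use Tarski's decision procedure for the real numbers, and the standard zero test for regular sequences [AS].

*Fourier coefficients.* The $E_i$ and their normalised bases are specified by first-order conditions with algebraic coefficients. They can therefore be found, with algebraic entries. The equations (4) with $m=1$ and $k\in\Omega$ involve only indices in $\Omega$. Together with $\operatorname{tr}c(0)=1$ they have a unique solution: $c(0)=\Gamma$ by the proof of Lemma 2, and iteration gives (5). For $k\notin\Omega$, equation (4) with $m=1$ involves only indices with $|l|<|k|$. So every $c(k)$ is exactly computable.

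*Equality of measures.* Iterating the map $Lk+j\mapsto k$ brings any point of $\mathbb Z^d$ into $\Omega$. So the span of all the $\mathbf x(k)$ is the smallest subspace that contains $\mathbf x(\Omega)$ and is invariant under the $A_j$. This subspace is computable. Applying this to the direct sum of two representations (9) decides whether two of our measures have the same Fourier coefficients. The same test decides whether $\lambda=dz$, because the coefficients of $dz$ satisfy (4) with the scalar function $B(z)=1$.

*Atoms.* By Wiener's lemma, $\lambda$ has atoms exactly when the limit of $Q^{-m}\sum_{k\in D_m}|\hat\lambda(k)|^2$ is positive. This sequence is a linear functional of
$$\Big(Q^{-1}\sum_jA_j\otimes\overline{A_j}\Big)^m\big(\mathbf x(0)\otimes\overline{\mathbf x(0)}\big),$$
so its limit can be computed from the Jordan form.

*Multiplicity.* Fix $\ell\le s$. Let $\mathcal D_m$ be the set of pairs $(z,V)$ with $\dim V=\ell$ that satisfy the darkness condition at the levels $1,\dots,m$. Identify $V$ with $P_V$. The condition at level $m$ is
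$$\sum_{w\in\tau^{-m}z}\big\|G_w-\ell^{-1}(\operatorname{tr}G_w)P_V\big\|_{\rm HS}^2=0,\qquad G_w=P_VB^{(m)}(w)^*B^{(m)}(w)P_V .$$
The sum is a polynomial in the real coordinates of $z$ and $P_V$. So the $\mathcal D_m$ form a decreasing chain of real algebraic sets, which stabilises by Hilbert's basis theorem.

A pair $(z,V)$ lies in $\mathcal D_{m+1}$ exactly when, for each $w\in\tau^{-1}z$, the map $B(w)|_V$ is either zero, or a nonzero multiple of an isometry with $(w,B(w)V)\in\mathcal D_m$. So the first equality $\mathcal D_{m+1}=\mathcal D_m$ persists for all larger $m$. Tarski's procedure detects this equality and decides whether the resulting set is empty. Doing this for each $\ell$ computes $n(E)$.

By parts 1 and 2, two substitutions with the same $(L,D)$ are spectrally isomorphic exactly when they have the same measures $\lambda$ with the same total multiplicities $\sum_{\lambda_i=\lambda}n_i$. We have shown that this is decidable. ∎

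## 4. Proof of Theorem B

Let $\mathcal R=\mathbb C[z_1^{\pm1},\dots,z_d^{\pm1}]$. This is a unique factorisation domain whose units are the nonzero monomials. A nonzero element of $\mathcal R$ vanishes only on a null subset of $\mathbb T^d$. On $\mathbb T^d$, the adjoint of a matrix over $\mathcal R$ is again a matrix over $\mathcal R$.

We need a known fact about invariant hypersurfaces of algebraic tori, and include a proof.

**Lemma 4.** If $0\ne g\in\mathcal R$ divides $g\circ\tau$, then each irreducible factor of $g$ is a unit times $z^k-a$, with $k\in\mathbb Z^d$ primitive and $|a|=1$.

*Proof.* Extend $\tau$ to a finite unramified endomorphism of $(\mathbb C^\times)^d$. It maps the zero set of $g$ into itself. Hence it maps each irreducible component onto a component, and every component is eventually periodic. The components of $\tau^{-1}\{z^k=a\}=\{z^{Lk}=a\}$ have the asserted form when $|a|=1$. So, after replacing $L$ by a power, it is enough to treat a component $Z=\{g_0=0\}$ with $g_0$ irreducible and $\tau Z=Z$.

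Let $\Lambda$ be the group generated by the differences of the exponents of $g_0$. Let $\kappa\ge1$ be its rank, and put $\Lambda'=\mathbb R\Lambda\cap\mathbb Z^d$.

The set $\tau^{-m}Z$ is the union of the translates $\xi Z$ with $\xi\in\ker\tau^m$. We have $\xi Z=Z$ exactly when $\xi^k=1$ for all $k\in\Lambda$. Since $\ker\tau^m$ is dual to $\mathbb Z^d/L^m\mathbb Z^d$, the number of distinct translates is
$$\gamma_m=[\Lambda:\Lambda\cap L^m\mathbb Z^d].$$
As $\tau^m$ is unramified, $g_0\circ\tau^m$ is squarefree. So it is a unit times a product of $\gamma_m$ polynomials of the form $g_0(\xi z)$.

Let $\mathcal N$ be the Newton polytope of $g_0$. It follows that $L^m\mathcal N$ is a translate of $\gamma_m\mathcal N$. Hence $\gamma_m=\gamma_1^m$. Also $L$ preserves $\mathbb R\Lambda$, and its determinant there has modulus $\gamma_1^\kappa$. Since $L$ is expanding, $\gamma_1>1$. Now
$$\gamma_1^m=[\Lambda:\Lambda\cap L^m\Lambda']\ge\frac{[\Lambda':L^m\Lambda']}{[\Lambda':\Lambda]}=\frac{\gamma_1^{\kappa m}}{[\Lambda':\Lambda]}\qquad\text{for all }m,$$
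so $\kappa=1$.

Let $k$ generate $\Lambda'$. By irreducibility, $g_0$ is a unit times $z^k-a$ with $a\ne0$. We have $Lk=bk$ for an integer $b$ with $|b|\ge2$. Then $\tau Z=Z$ gives $a^b=a$, so $|a|=1$. ∎

We now prove the theorem. The implication 3 ⇒ 2 is trivial. If 2 holds, then $Y\,dz$ is a nonzero multiple of $\Sigma$ by Lemma 2, which gives 1.

Assume 1. Then $\lambda=dz$ by ergodicity. Lemma 3 and (2) give a measurable field $P$ of rank $n$ projections with $\Sigma=n^{-1}P\,dz$ and
$$P(z)=\Theta_z\big(P(\tau z)\big)\ \text{ a.e.},\qquad\text{where }\Theta_z(Y)=B(z)YB(z)^*.\tag{10}$$
We show in turn that $P$ is semialgebraic, rational, and polynomial.

**Step 1: the rational hull.** A *rational bundle* is a family of subspaces obtained by evaluating, at a.e. $z\in\mathbb T^d$, a basis of a subspace defined over the field $\mathbb C(z_1,\dots,z_d)$. Its dimension is a.e. constant. Intersections of rational bundles are rational bundles. So are their pull-backs by $\tau$, and their images and kernels under linear maps that depend rationally on $z$. All statements in Steps 1 and 2 hold for a.e. $z$.

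Let $\mathcal V$ be the smallest rational bundle of $s\times s$ matrices with $P(z)\in\mathcal V(z)$. Let $\mathcal F$ be the smallest rational bundle of vectors with $\operatorname{ran}P(z)\subset\mathcal F(z)$. We prove three facts.

(a) *The maps $\Theta_z:\mathcal V(\tau z)\to\mathcal V(z)$ and $B(z):\mathcal F(\tau z)\to\mathcal F(z)$ are bijections.*

By (10), the rational bundle $\Theta_z\mathcal V(\tau z)$ contains $P(z)$, so it contains $\mathcal V(z)$. Its dimension is at most $\dim\mathcal V$, so equality holds and the map is injective. The argument for $\mathcal F$ is the same.

(b) *For $Y\in\mathcal V(\tau z)$, we have $\Theta_zY\ge0$ if and only if $Y\ge0$.*

The orthogonal projection $\Pi(z)$ onto $\mathcal F(z)$ is rational in $z$. So $\{Y:Y=\Pi(z)Y\Pi(z)\}$ is a rational bundle. It contains $P(z)$, and hence $\mathcal V(z)$. Thus every $Y\in\mathcal V(\tau z)$ is supported on $\mathcal F(\tau z)$, where $B(z)$ is injective by (a). This gives (b).

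(c) *For $Y\in\mathcal V(\tau z)$, we have $\operatorname{tr}\Theta_zY=\operatorname{tr}Y$.*

The $Y\in\mathcal V(\tau z)$ with this property form a rational bundle in the variable $z$. It contains $P(\tau z)$, for which both traces equal $n$. Its image under $\Theta_z$ therefore contains $P(z)$, and hence all of $\mathcal V(z)$. By (a), it is all of $\mathcal V(\tau z)$.

**Step 2: $P$ is semialgebraic.** We select a canonical point of an invariant convex set. A related idea is used for semigroups of constant matrices in [PV]. Put
$$\mathcal C(z)=\{Y\in\mathcal V(z):Y\ge0,\ \operatorname{tr}Y=n\}.$$
This set is compact and convex, and it contains $P(z)$. By (a)–(c), $\Theta_z$ maps $\mathcal C(\tau z)$ bijectively onto $\mathcal C(z)$.

Let $V(z)\subset\mathcal F(z)$ be the span of the ranges of the elements of $\mathcal C(z)$. By convexity, some element has range exactly $V(z)$. By strict concavity of $\log\det$, the function $Y\mapsto\det(Y|_{V(z)})$ has a unique maximiser $Y_0(z)$ on $\mathcal C(z)$.

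The matrix $B(z)$ maps $V(\tau z)$ bijectively onto $V(z)$. So $\Theta_z$ multiplies this determinant by a positive factor that does not depend on $Y$. Hence $Y_0(z)=\Theta_z(Y_0(\tau z))$.

The graph of $Y_0$ is defined by a first-order formula over $\mathbb R$. By the Tarski–Seidenberg theorem, $Y_0$ is a semialgebraic function on a semialgebraic subset of $\mathbb T^d$ of full measure. It is bounded, it has trace $n$, and $Y_0\,dz$ is fixed by $\mathcal T$. Lemma 2 gives $Y_0=P$ a.e.

A semialgebraic function is real analytic outside a set of lower dimension [BCR]. So $P$ agrees a.e. with a real analytic function on some nonempty open set $O\subset\mathbb T^d$.

**Step 3: $P$ is rational.** Choose $m$ with $\tau^mO=\mathbb T^d$. By (a), the map $Y\mapsto B^{(m)}(w)YB^{(m)}(w)^*$ is injective on $\mathcal V(\tau^mw)$. It therefore has a left inverse there that is rational in $w$. Clearing denominators, we get
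$$h(w)P(\tau^mw)=J_w\big(P(w)\big)\quad\text{a.e.},$$
where $0\ne h\in\mathcal R$ and $J$ is a linear map with coefficients in $\mathcal R$.

The product $\prod_{\xi\in\ker\tau^m}h(\xi w)$ is invariant under $\ker\tau^m$. So it equals $g(\tau^mw)$ for some nonzero $g\in\mathcal R$. Then $(gP)\circ\tau^m$ agrees a.e. with an analytic function on $O$. The map $\tau^m:O\to\mathbb T^d$ is a surjective local analytic diffeomorphism. So $gP$ agrees a.e. with an analytic function on all of $\mathbb T^d$, and its Fourier coefficients decay exponentially.

Let $y:\mathbb Z^d\to\mathbb C$ be the coefficient sequence of one entry of $gP$. Call the sequences $k\mapsto y(L^mk+j)$, $j\in D_m$, its *decimations of order $m$*. If $\Omega$ is chosen large enough, then $y(k)$ is a fixed linear functional of $\mathbf x(k)$. By (9), so is every decimation. So the decimations span a finite-dimensional space of exponentially decaying sequences.

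Let $\mathcal Y_m$ be the span of the decimations of order at least $m$. These spaces decrease, so $\mathcal Y_{m_0}=\mathcal Y_{m_0+1}$ for some $m_0$. Arrange a basis of $\mathcal Y_{m_0}$ as a column $\mathbf y$. Since $\mathcal Y_{m_0+1}$ is spanned by the first-order decimations of this basis, there are matrices $C_j$ with
$$\mathbf y(k)=\sum_{j\in D}C_j\,\mathbf y(Lk+j).$$
Iteration gives $\|\mathbf y(k)\|\le C^m\max_{j\in D_m}\|\mathbf y(L^mk+j)\|$. For $j\in D_m$ we have
$$|L^mk+j|\ge\theta^{-m}\Big(|k|-\frac{\theta\Delta}{1-\theta}\Big),$$
and the bracket is positive for $k\notin\Omega$. For such $k$ the maximum decays doubly exponentially in $m$, so $\mathbf y(k)=0$.

Thus all decimations of order $m_0$ have finite support, and so does $y$. Hence $gP$ is a Laurent polynomial.

**Step 4: $P$ is a Laurent polynomial.** Now let $g\in\mathcal R$ be the least common denominator of the entries of $P$. By (10), $(g\circ\tau)P$ has entries in $\mathcal R$, so $g$ divides $g\circ\tau$.

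Suppose $g$ is not a unit. By Lemma 4, after a monomial change of coordinates it has a factor $z_1-a$ with $|a|=1$. Since $P$ is a projection a.e., continuity gives $\|gP\|\le|g|$ on all of $\mathbb T^d$. So $gP$ vanishes on $\{a\}\times\mathbb T^{d-1}$, and $z_1-a$ divides all its entries. This contradicts the minimality of $g$.

So $P$ is a Laurent polynomial. By continuity, (10) and the projection identities hold everywhere. This proves 1 ⇒ 3.

**Step 5: $n\ge2$.** Suppose $n=1$. By unique factorisation, $P=vu$, where $v$ is a column over $\mathcal R$ whose entries have no common factor and $u$ is a row over $\mathcal R$. From $P=P^*$ we get $u=hv^*$ with $h\in\mathcal R$. Then $1=\operatorname{tr}P=h\,v^*v$. So $v^*v$ is a unit that is positive on $\mathbb T^d$, that is, a positive constant. After rescaling, $P=vv^*$ and $v^*v=1$.

By (10),
$$B^{(m)}(z)\,v(\tau^mz)=\phi_m(z)\,v(z),$$
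where $\phi_m=v^*B^{(m)}(v\circ\tau^m)\in\mathcal R$ has modulus $1$ on $\mathbb T^d$. So $\phi_m$ is a monomial with a coefficient of modulus $1$, and the largest norm of a coefficient on the right does not depend on $m$.

Write $v=\sum_lv_lz^l$. The exponents $j+L^ml$ with $j\in D_m$ are distinct, so the coefficients on the left are the vectors $B_j^{(m)}v_l$. By (3) these tend to $0$ uniformly as $m\to\infty$. This is a contradiction. ∎

## 5. Proof of Theorem C

### Part 1

Suppose the spectrum is not singular. By Theorems A and B, some minimal subspace has a Laurent polynomial $P=\sum_kP_kz^k$ with
$$P=B^{(m)}\,(P\circ\tau^m)\,B^{(m)*}\qquad\text{for all }m.\tag{11}$$
Here $P_0\ne0$, since $\operatorname{tr}P_0=n$. If $r_j$ is bijective, then $f\mapsto f\circ r_j$ is injective, so $B_j$ is invertible.

We use the following observation. For any translation-invariant total order on $\mathbb Z^d$, the leading term of a product of matrix Laurent polynomials is the product of their leading terms, provided that this product is nonzero.

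*Block substitutions.* Let $j^+$ and $j^-$ be opposite corners with bijective instructions. Order $\mathbb Z^d$ lexicographically, after reversing the sign of each coordinate in which $j^+$ vanishes. Then $j^+$ is the largest digit and $j^-$ is the smallest. The matrix $L$ preserves the order, and $Lk\succeq k$ whenever $k\succeq0$.

Let $k\succeq0$ be the leading exponent of $P$. For $m=1$, the right side of (11) has the nonzero leading term
$$B_{j^+}P_kB_{j^-}^*\,z^{Lk+j^+-j^-}.$$
Its exponent is strictly larger than $k$, a contradiction.

*General shapes.* Order $\mathbb Z^d$ by a real linear form $\varphi$ that is injective on $\mathbb Z^d$. The leading coefficients of $B\circ\tau^i$ and of $(B\circ\tau^i)^*$ come from vertices of the convex hull of $D$, so they are invertible. The leading exponent of $P\circ\tau^m$ has $\varphi\ge0$. By (11), the leading exponent $k$ of $P$ therefore satisfies
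$$\varphi(k)\ge\max_{D_m}\varphi-\min_{D_m}\varphi\qquad\text{for all }m.$$
By the Følner condition, every vector of $\mathbb Z^d$ lies in $D_m-D_m$ for large $m$. So the right side is unbounded, a contradiction. ∎

### Part 2

By Lemma 1, $K_0$ has a basis of rational-valued functions. In this basis the matrices $\sqrt Q\,B_j$ are rational. So the space $\mathcal P$ of Laurent polynomial solutions of $Y=B(Y\circ\tau)B^*$ is spanned by solutions with rational coefficients. Hence, with $\mathbf 1=(1,\dots,1)$, the subspace
$$V=\sum_{Y\in\mathcal P}\operatorname{ran}Y(\mathbf 1)$$
is defined over $\mathbb Q$.

To identify $V$, pass to the basis of $K_0$ formed from the normalised bases of the $E_i$. In this basis $B$ and $\Sigma$ are block diagonal. Let $P$ be the block diagonal matrix whose $i$-th block is the projection of Theorem B if $\lambda_i=dz$, and zero otherwise. Then $P\in\mathcal P$, and $P(\mathbf 1)$ has rank $N$.

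The space $\mathcal P$ is spanned by its Hermitian elements. For such an element $Y$, choose $C$ with $\pm Y(z)\le C\Gamma$ for all $z$. Applying $\mathcal T^m$ and using (6) gives $\pm Y\,dz\le C\Sigma$. Taking absolutely continuous parts gives $\pm Y\le CP$ a.e., and hence everywhere by continuity. So $V=\operatorname{ran}P(\mathbf 1)$.

The identity $P(\mathbf 1)=B(\mathbf 1)P(\mathbf 1)B(\mathbf 1)^*$ says that $B(\mathbf 1)$ restricts to a unitary operator on $V$. The characteristic polynomial of $\sqrt Q\,B(\mathbf 1)|_V$ therefore has degree $N$, rational coefficients, and all its roots of modulus $\sqrt Q$.

This polynomial divides the characteristic polynomial of $M$, because $\sqrt Q\,B(\mathbf 1)$ represents, up to transposition, the restriction of $M^{\mathsf T}$ to $K_0$. By Gauss's lemma it has integer coefficients. Its constant term is $\pm Q^{N/2}$, so $N$ is even unless $Q$ is a square. Finally, $N\ne1$ by the last assertion of Theorem B. ∎

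### Part 3

Suppose $N>0$. For the corresponding minimal subspace, (11) gives $\|B^{(m)}(z)\|\ge1$ for all $z$. In a suitable fixed basis, $Q^{-m/2}R^{(m)}(z)$ is block triangular with this matrix as a diagonal block. The lower bound follows.

Suppose $N=0$. Take $E=K$ with the basis of indicator functions of letters, so that $B=Q^{-1/2}R$. We first show that $\int\|B^{(m)}\|\,dz\to0$, as in the $L^1$ criterion for scalar Riesz products [Bo].

Put $u_m=\operatorname{tr}(B^{(m)}\Gamma B^{(m)*})$. By (6), $u_m\,dz$ converges weak\* to the singular measure $\operatorname{tr}\Sigma$. Given $\varepsilon>0$, singularity provides a continuous $\varphi>0$ with $\int\varphi\,d\operatorname{tr}\Sigma<\varepsilon$ and $\int\varphi^{-1}dz<\varepsilon$. By Cauchy–Schwarz, $\limsup_m\int u_m^{1/2}dz\le\varepsilon$. Since $\Gamma>0$, it follows that $\int\|B^{(m)}\|\,dz\to0$.

To obtain a rate, put
$$a_m=\sup_z\,Q^{-m}\sum_{w\in\tau^{-m}z}\|B^{(m)}(w)\| .$$
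Then $a_{m+m'}\le a_ma_{m'}$ and $\int\|B^{(m)}\|\,dz\le a_m$.

Choose $\psi\in C_c^\infty(\mathbb R^d)$ equal to $1$ on the bounded set $\bigcup_mL^{-m}D_m$, and put $F_m(z)=\sum_k\psi(L^{-m}k)z^k$. Then $B^{(m)}=B^{(m)}*F_m$. Poisson summation gives
$$Q^{-m}\sum_{\xi\in\ker\tau^m}|F_m(\xi z)|\le\sup_{x\in\mathbb R^d}\sum_{l\in\mathbb Z^d}|\hat\psi(l-x)|=:C_\psi<\infty .$$
Hence $a_m\le C_\psi\int\|B^{(m)}\|\,dz\to0$. A submultiplicative sequence that tends to zero does so exponentially, which proves the upper bound.

If $N=0$, Jensen's inequality now gives $\chi<\frac12\log Q$. If $N>0$, the lower bound gives $\chi\ge\frac12\log Q$. ∎

## 6. An example

Bartlett asked whether the presence of a Lebesgue component is unchanged when the instructions are rearranged [Ba, §4.2]. Theorem B gives a quick negative answer.

The square of the Rudin–Shapiro substitution is $a\mapsto aba\bar b$, $b\mapsto ab\bar ab$, extended to $\bar a,\bar b$ by the bar symmetry. It has a Lebesgue component. Exchanging the last two instructions gives
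$$\zeta:\quad a\mapsto ab\bar ba,\qquad b\mapsto abb\bar a .$$
This substitution has the same matrix $M$, so it is primitive. It is aperiodic, because the mean-zero function $1_a-1_{\bar a}$ has the unbounded sums $2^m$ over the words $\zeta^m(a)$.

The space $K$ is the sum of the even and the odd functions under the bar symmetry. Both parts are invariant and two-dimensional. The even part is not minimal, since it contains the constants.

Suppose a minimal subspace $E$ had $\lambda=dz$. By Theorem B, $\dim E\ge n(E)\ge2$. So $E$ would be isomorphic to the odd part, with $P=I$, and then $|\det B|\equiv1$ on $\mathbb T$. But on the odd part
$$B(z)=\frac12\begin{pmatrix}1+z^3&1-z^3\\ z-z^2&z+z^2\end{pmatrix},\qquad\det B(z)=\tfrac12z^2(1+z^2).$$
Hence $\zeta$ has singular spectrum.
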